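\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage{amsmath}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}[theorem]{\bf Remark}
\numberwithin{equation}{section}

\newcommand{\dbar}{\bar\partial}
\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\EE}{\mathcal E}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title[Analytic embeddings of proper $G$-manifolds]{Real-analytic embeddings of proper $G$-manifolds in the regular representation}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For an arbitrary Lie group $G$, we show that the real-analytic structure of a proper $G$-manifold is unique. We also prove equivariant forms of the embedding theorems of Grauert and Nash, with values in finitely many copies of the regular representation. The analytic maps come from the Bergman projection of a thickened Grauert tube.
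\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a Lie group, possibly with infinitely many components, acting smoothly and properly on an $n$-dimensional manifold $X$. In his work on Hilbert's fifth problem, Illman \cite{I} showed that $X$ has a compatible real-analytic structure in which the action is real-analytic; see \cite{MT} for groupoids. The uniqueness of this structure has been known only under restrictions. It holds for compact $G$ by \cite{MS}. After work of Kutzschebauch \cite{Ku}, Illman and Kankaanrinta \cite{IK} proved it for closed subgroups of Lie groups with finitely many components. The same hypothesis is needed for the analytic results of \cite{K2}. Uniqueness is also known for reduced orbifolds \cite{K3}. To our knowledge the general case has remained open.

Without a group, uniqueness comes from the embedding theorem of Morrey and Grauert \cite{M1,Gr}. A noncompact group may have too few finite-dimensional representations, so an equivariant version must allow a Hilbert space as its target. Smooth equivariant embeddings in Hilbert spaces were constructed in \cite{K1}. The isometric embedding theorems of Nash \cite{N2,N3} (see also \cite{GJ,Gro}) were made equivariant by Moore and Schlafly \cite{MSc} when $G$ and $X$ are compact. For noncompact groups we know only of special cases, such as the hyperbolic plane \cite{Bi} and Bieberbach groups \cite{BQ}.

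We treat all of these questions with no hypothesis on $G$ or on $X/G$. Write $L^2(G,\RR^N)$ for the sum of $N$ copies of the real regular representation. We prove two theorems.

\begin{theorem}\label{embed}
Let a Lie group $G$ act properly and real-analytically on an $n$-manifold $X$.
\begin{enumerate}
\item There is a closed, equivariant, real-analytic embedding of $X$ in $L^2(G,\RR^{2n+2})$.
\item For every invariant real-analytic Riemannian metric on $X$ there is an equivariant, real-analytic, isometric embedding of $X$ in $L^2(G,\RR^N)$, where $N$ depends only on $n$.
\end{enumerate}
Statement $(2)$ also holds with ``smooth'' in place of ``real-analytic'' throughout.
\end{theorem}

\begin{theorem}\label{approx}
Let $X$ and $Y$ be real-analytic $G$-manifolds, with $X$ proper, and let $f:X\to Y$ be an equivariant map of class $C^m$, $0\le m<\infty$. If $\mathcal U$ is an invariant open subset of the jet space $J^m(X,Y)$ containing $j^mf(X)$, then there is an equivariant real-analytic map $f':X\to Y$ with $j^mf'(X)\subset\mathcal U$.
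\end{theorem}

\begin{corollary}\label{unique}
Two proper real-analytic $G$-manifolds which are equivariantly $C^1$-diffeomorphic are equivariantly real-analytically diffeomorphic. Thus the analytic structure of \cite{I} is unique up to equivariant isomorphism, for every Lie group $G$.
\end{corollary}

\begin{rem}
The isometry group of a connected real-analytic Riemannian manifold acts properly and analytically. So every such manifold has an analytic isometric embedding in Hilbert space under which all of its isometries extend to orthogonal operators. Section \ref{example} shows that an infinite-dimensional target cannot be avoided.
\end{rem}

The setting comes from Della Sala and Perez \cite{DP}, who obtain unitary representations from square-integrable holomorphic functions on the invariant Grauert tubes of \cite{HHK}. They thicken the tube by a complex variable on which $G$ acts trivially, work in the Bergman space of the thickened tube, and return to a slice by Fubini's theorem. Their argument rests on von Neumann dimension, as in \cite{GHS}, and needs a free cocompact action of a unimodular group.

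We use a weight on the tube whose curvature grows as the tube gets thinner; it can be described by a similar thickening. The corresponding Bergman projection is canonical, so it commutes with $G$, and no analytic object has to be averaged. Equivariant maps are usually not square-integrable, but an estimate of Combes--Thomas type \cite{CT} lets the projection act on them. We then show that it hardly moves a map which is almost holomorphic. Approximation by solving $\dbar$ on thin tubes goes back to H\"ormander and Wermer \cite{HW}. The isometric statement uses, in addition, Nash's spirals \cite{N1} and G\"unther's form of the perturbation problem \cite{Gu}.

\section{Preliminaries}

\subsection{Gauges and rescaled metrics}\label{gauges}
Manifolds and Lie groups are Hausdorff and second countable, and $n\geq1$. We fix a right Haar measure $dt$, so that $(t\xi)(t')=\xi(t't)$ is an orthogonal action on $L^2(G,\RR^N)$. The letter $\EE$ denotes a separable real Hilbert space with a strongly continuous orthogonal representation of $G$. A map into $\EE$ is \emph{analytic} if it is locally the restriction of a holomorphic map into the complexification $\EE_\CC$. A set of the form $GK$, with $K$ compact, is called \emph{$G$-compact}.

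The following objects exist on every smooth proper $G$-manifold, by the invariant partitions of unity of \cite{P}.
\begin{enumerate}
\item A smooth function $c\geq0$ whose support meets each $G$-compact set in a compact set, with $\int_Gc(tx)^2\,dt=1$ for all $x$.
\item A smooth invariant function $\tau\geq0$ with $G$-compact sublevel sets.
\item Smooth invariant functions $\theta_k$, $k\geq0$, with $\sum\theta_k^2=1$ and $\supp\theta_k\subset\{|\tau-k|<1\}$.
\item A smooth invariant Riemannian metric $g$.
\end{enumerate}
We add $d\tau^2$ to $g$, which makes it complete. Indeed, a Cauchy sequence then stays in a $G$-compact set, and on such a set the closed balls of some fixed radius are compact.

A \emph{gauge} is a positive, continuous, invariant function on $X$. A locally bounded invariant function is dominated by a gauge. An invariant function with positive local lower bounds dominates one. In particular this applies to the supremum and the infimum of a gauge over unit balls.

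Two maps into $\EE$, or two tensor fields, are \emph{$\epsilon$-close in $C^m$} if their difference $A$ satisfies $\sum_{j\le m}|\nabla^jA|<\epsilon$ at every point. Let $f:X\to\EE$ be equivariant, and suppose that $j^mf(X)$ lies in an invariant open set of jets. The fibrewise distance from $j^mf(x)$ to the complement of this set dominates a gauge $\epsilon$. Hence the set contains the jets of all maps which are $\epsilon$-close to $f$ in $C^m$.

For any gauge $\epsilon$ and any $m$ there is a smooth invariant function $s>0$ which is $\epsilon$-close to $0$ in $C^m$: take $s=\sum\delta_k\theta_k^2$ with small constants $\delta_k>0$. We say that a statement holds for \emph{small} $s$ if it holds for all such $s$, with $\epsilon$ and $m$ depending only on data fixed before $s$. The symbol $O(1)$ denotes a quantity bounded by a gauge independent of $s$. Thus $O(1)s$ can be made smaller than any prescribed gauge.

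Put $\hat g=s^{-2}g$. A \emph{rescaled chart} at $x$ is a map $y\mapsto\exp^g_x(s(x)y)$, $|y|<2$, where $y$ is written in a $g$-orthonormal basis of $T_xX$.

\begin{lemma}\label{scale}
Fix $m$ and $\delta>0$. For small $s$ the metric $\hat g$ is complete, and in every rescaled chart the functions $s/s(x)-1$ and $\hat g_{ij}-\delta_{ij}$ have $C^m$ norm less than $\delta$. If $X$ is connected and $d_x$ is the $\hat g$-distance from $x$, then also
\begin{equation}\label{growth}
s\le s(x)e^{\delta d_x},\qquad \int_Xe^{-2d_x}\,dV_{\hat g}\le C,
\end{equation}
where $C$ depends only on $n$.
\end{lemma}
\begin{proof}
Completeness holds because $s\le1$. In normal coordinates at $x$, on a ball whose radius is a gauge, the derivatives of $g_{ij}$ up to order $m+1$ are $O(1)$. Rescaling multiplies a derivative of order $j$ by $s(x)^j$, and this gives the claims about the charts. The first inequality in \eqref{growth} follows from $|d\log s|_{\hat g}=|ds|_g\le\delta$. Finally, the curvature of $\hat g$ is as small as we please. By Bishop's comparison theorem its balls of radius $R$ then have volume at most $Ce^R$, which gives the second inequality.
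\end{proof}

\subsection{Invariant complexifications}\label{complex}
Now let $X$ and the action be analytic. The next statement is of the kind proved in \cite{HHK}. We include a proof which places no restriction on the components of $G$. Let $p:TX\to X$ be the projection, and identify $X$ with the zero section.

\begin{prop}\label{tube}
Some invariant open neighborhood $Z$ of $X$ in $TX$ has an invariant complex structure which makes it a complexification of $X$. That is, near each point of $X$ there are holomorphic coordinates in which $X$ is $\RR^n$ and which restrict to analytic coordinates on $X$.
\end{prop}
\begin{proof}
Let $(X^\CC,J)$ be a complexification \cite{WB}, which we may take to be a tubular neighborhood of $X$. For compact $C\subset G$ and $x\in X$, the transformations $t\in C$ extend holomorphically to a common neighborhood of $x$, smoothly in $t$. The group law persists by the identity theorem. Call an object \emph{invariant near $X$} if, for all such $C$ and $x$, the identity expressing its invariance holds for all $t\in C$ on some neighborhood of $x$.

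Extend $c$ to $X^\CC$ by the tubular retraction, and let $\gamma_0$ be any metric on $X^\CC$. Near $x\in X$ put
\[\gamma=\int_Ct^*(c^2\gamma_0)\,dt,\]
where $C$ is a compact neighborhood of the compact set $\{t:tx\in\supp c\}$. The germ of $\gamma$ at $x$ does not depend on $C$, and one $C$ serves for all points of $X$ near $x$. So these germs define a metric on a neighborhood of $X$. It is invariant near $X$ because $dt$ is right invariant.

The map $z\mapsto\exp^\gamma(Jz)$ is a diffeomorphism from a neighborhood of $X$ in $TX$ onto a neighborhood of $X$ in $X^\CC$, and it is equivariant near $X$. The pullback $J_0$ of $J$ under this map is therefore invariant near $X$.

For compact $K\subset X$, the sets $F=GK\cap\supp c$ and $C=\{t:tF\cap F\neq\emptyset\}$ are compact. Hence there is $\epsilon_K>0$ such that $t^*J_0=J_0$ at $z$ whenever $t\in C$, $p(z)\in F$ and $|z|<\epsilon_K$. At a point $z$ with $p(z)\in GK$ and $|z|<\epsilon_K$, define $J_1=t^*J_0$, where $t$ is any element with $tp(z)\in\supp c$. By the choice of $\epsilon_K$ this does not depend on $t$, so $J_1$ is invariant.

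Let $Z$ be the interior of the union of these sets over all $K$. If $c(tp(z))>0$, then the same $t$ serves in a neighborhood of $z$. So $J_1$ is locally the pullback of $J_0$ by an element of $G$, and it has the required charts.
\end{proof}

The invariant function $\varphi(z)=|z|_g^2$ has a nondegenerate minimum along the totally real submanifold $X$, so it is strictly plurisubharmonic there. After shrinking $Z$, the form $\omega=i\partial\dbar\varphi$ is an invariant K\"ahler form. Fix a gauge $\epsilon_0$ with
\[Z_0=\{z:|z|\le\epsilon_0(p(z))\}\subset Z.\]
We regard functions on $X$ as functions on $Z$ by means of $p$. Since $p:Z_0\to X$ is proper, every continuous invariant function on $Z_0$ is $O(1)$.

\section{Bergman projections of thickened tubes}\label{bergman}

For small $s$ put $r=s^2$ and $\rho=\varphi-r^2$. Define the tube and its thickening by
\[M=\{\rho<0\}\subset Z_0,\qquad \tilde M=\{(z_0,z)\in\CC\times M:|z_0|^2+\rho(z)<0\},\]
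with $G$ acting trivially on $z_0$. Integrating out $z_0$ turns the volume of $\tilde M$ into a constant multiple of the invariant measure
\[d\mu=(-\rho)\,dV_\omega\]
on $M$. By Fubini's theorem and the mean value inequality, restriction to the slice $z_0=0$ maps the Bergman space of $\tilde M$ onto the space of holomorphic functions in $L^2(M,\mu)$; compare \cite{FR,DP}. Let $P$ be the orthogonal projection of $L^2(M,\mu)$ onto this space.

We give $(0,1)$-forms the pointwise norm $4r|\alpha|_\omega$. Thus
\[\|F\|^2=\int_M|F|^2d\mu,\qquad\|\alpha\|^2=\int_M16r^2|\alpha|^2_\omega\,d\mu .\]
We use the following form of H\"ormander's estimate, due to Demailly \cite{De}. Suppose that a K\"ahler manifold $(M,\omega)$ carries some complete K\"ahler metric. Suppose also that $\psi$ is smooth and $i\partial\dbar\psi+\operatorname{Ric}\omega\geq a\omega$ for a positive continuous function $a$. Then every $\dbar$-closed $(0,1)$-form $\alpha$ for which the right side below is finite equals $\dbar\sigma$ for some $\sigma$ with
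\[\int|\sigma|^2e^{-\psi}dV_\omega\le\int a^{-1}|\alpha|^2_\omega e^{-\psi}dV_\omega .\]

\begin{lemma}\label{gap}
For small $s$ we have $\|F-PF\|\le\frac12\|\dbar F\|$ whenever $F$ and $\dbar F$ are square-integrable.
\end{lemma}
\begin{proof}
Let $\psi=-\log(-\rho)$, so that $d\mu=e^{-\psi}dV_\omega$. For small $s$ we have $i\partial\dbar\rho\geq\omega/2$ on $M$. Since $0<-\rho\le r^2$,
\[i\partial\dbar\psi\geq\frac{\omega}{2r^2}+i\partial\psi\wedge\dbar\psi .\]
The first term on the right dominates $p^*g$. So along a curve of finite length for the K\"ahler metric $i\partial\dbar\psi$, the projection to $X$ stays in a compact set and $\psi$ stays bounded. Such a curve stays in a compact subset of $M$, and hence this metric is complete.

The Ricci form of $\omega$ is $O(1)$, so we may take $a=1/(4r^2)$. We obtain $\sigma$ with $\dbar\sigma=\dbar F$ and $\|\sigma\|\le\frac12\|\dbar F\|$. As $F-\sigma$ is holomorphic, $\|F-PF\|\le\|\sigma\|$.
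\end{proof}

\begin{lemma}\label{weights}
Let $w$ be a bounded, locally Lipschitz real function on $M$ with $4r|\dbar w|_\omega\le\frac12$ almost everywhere. Then
\begin{equation}\label{ct}
\|e^wPF\|\le2\|e^wF\|,\qquad\|e^w(F-PF)\|\le2\|e^w\dbar F\|.
\end{equation}
Here $F\in L^2(M,\mu)$, and in the second inequality $\dbar F$ is also square-integrable.
\end{lemma}
\begin{proof}
Let $D$ be the maximal closed extension of $\dbar$ from functions to $(0,1)$-forms, and consider the self-adjoint operator
\[\mathcal D=\begin{pmatrix}0&D^*\\D&0\end{pmatrix}.\]
By Lemma \ref{gap}, $D$ is bounded below by $2$ on $(\ker D)^\perp$. The same is then true of $D^*$ on $(\ker D^*)^\perp$. So the spectrum of $\mathcal D$ meets $(-2,2)$ at most in $0$, and $\|(\zeta-\mathcal D)^{-1}\|\le1$ for $|\zeta|=1$.

Multiplication by $e^{\pm w}$ preserves the domain of $D$, and $e^{\pm w}De^{\mp w}=D\mp\dbar w$. Taking adjoints, we see that it preserves the domain of $\mathcal D$, and that $e^w\mathcal De^{-w}-\mathcal D$ has norm at most $\frac12$. A Neumann series gives
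\[\|e^w(\zeta-\mathcal D)^{-1}e^{-w}\|\le2,\qquad|\zeta|=1.\]
Both inequalities now follow from the formulas
\begin{align*}
(PF,0)&=\frac1{2\pi i}\oint_{|\zeta|=1}(\zeta-\mathcal D)^{-1}(F,0)\,d\zeta,\\
(PF-F,0)&=\frac1{2\pi i}\oint_{|\zeta|=1}(\zeta-\mathcal D)^{-1}(0,DF)\,\frac{d\zeta}{\zeta}.\qedhere
\end{align*}
\end{proof}

By expansion in an orthonormal basis, both lemmas hold for maps into $\EE_\CC$. On these maps $G$ acts unitarily by $(tF)(z)=t(F(t^{-1}z))$. This action preserves the holomorphic maps, so it commutes with $P$.

Assume now that $X$ is connected, and write $\|\cdot\|_x=\|e^{-2d_x}\cdot\|$. For different $x\in X$ these norms are equivalent. Let $\mathcal H$ be the space of maps $M\to\EE_\CC$ on which they are finite.

\begin{lemma}\label{extend}
For small $s$, the projection $P$ extends to a bounded operator on $\mathcal H$ which commutes with $G$ and whose range consists of holomorphic maps. If $F\in\mathcal H$ and $\|\dbar F\|_x<\infty$, then
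\begin{equation}\label{main}
\|F-PF\|_x\le2\|\dbar F\|_x\qquad\text{for every }x\in X.
\end{equation}
\end{lemma}
\begin{proof}
We have $r|\dbar d_x|_\omega=O(1)r/s=O(1)s$, uniformly in $x$. So Lemma \ref{weights} applies to $w=-2\min(d_x,R)$. Letting $R\to\infty$, we get \eqref{ct} with $w=-2d_x$ for the same class of $F$.

Since $L^2(M,\mu)$ is dense in $\mathcal H$, the operator $P$ extends. The extension has holomorphic values, because convergence in $\mathcal H$ implies local $L^2$ convergence. It commutes with $G$ because each element of $G$ acts boundedly on $\mathcal H$.

Finally let $\chi_R=\min(1,\max(0,R-d_x))$. Then $\chi_RF$ and $\dbar(\chi_RF)$ are square-integrable, and they converge to $F$ and $\dbar F$ in $\|\cdot\|_x$ as $R\to\infty$. This gives \eqref{main}.
\end{proof}

We can now prove the result on which the rest of the paper depends.

\begin{theorem}\label{hilbert}
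Let $X$ be a proper analytic $G$-manifold, $f:X\to\EE$ an equivariant $C^m$ map, and $\epsilon$ a gauge. Then some equivariant analytic map $X\to\EE$ is $\epsilon$-close to $f$ in $C^m$.
\end{theorem}
\begin{proof}
It suffices to treat one component of $X$ from each orbit of components, with its stabilizer in place of $G$, and then to extend by equivariance. So let $X$ be connected.

We may also assume that $f$ is smooth. Indeed, let $f_1$ be a smooth approximation of $f$ in the ordinary Whitney $C^m$ topology. The map
\[f_2(x)=\int_Gc(tx)^2\,t^{-1}f_1(tx)\,dt\]
is smooth and equivariant, and the same formula with $f$ in place of $f_1$ returns $f$. The measure of $\{t:tx\in\supp c\}$ is bounded by a gauge. So $f_2$ is as close to $f$ as we wish if $f_1$ is close enough.

\emph{Step 1: an almost holomorphic extension.} Put $q=3m+2n+2$. We claim that there is a unique smooth $\tilde f:TX\to\EE_\CC$ which is a polynomial of degree at most $q$ on each fibre, equals $f$ on $X$, and has $\dbar\tilde f$ vanishing to order $q$ along $X$.

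For local existence, use coordinates $x+iy$ from Proposition \ref{tube}. Take $\sum_{|\nu|\le q}\partial^\nu f(x)(iy)^\nu/\nu!$, and replace it by its Taylor polynomial of degree $q$ along the fibres of $TX$. For uniqueness, let $F$ be the difference of two solutions. If $F=O(|y|^j)$ with $1\le j\le q$, then $\partial_yF=i\partial_xF+O(|y|^q)$ gives $F=O(|y|^{j+1})$. Thus $F$ vanishes to order $q+1$, and so $F=0$.

By uniqueness $\tilde f$ is globally defined and equivariant. Hence on $Z_0$, with derivatives taken in the metric $\omega$,
\begin{equation}\label{flat}
|\tilde f|=O(1),\qquad|\nabla^j\dbar\tilde f|=O(1)|z|^{q-j}\quad(j\le m).
\end{equation}
All of this is independent of $s$, which we choose only now.

\emph{Step 2: the weighted estimate.} On $M$ we have $|z|<r$ and $-\rho\le r^2$. Integrate first over the fibres of $p$, and use the spare powers of $s$ to absorb the factors $O(1)$. For small $s$ this gives
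\[\|\tilde f\|_x^2\le\int_Xe^{-4d_x}dV_{\hat g},\qquad
\|\dbar\tilde f\|_x^2\le\int_Xe^{-4d_x}r^{2q}\,dV_{\hat g}.\]
By \eqref{growth} with $\delta=1/(2q)$ we have $r^{2q}\le r(x)^{2q}e^{2d_x}$. Therefore $\tilde f\in\mathcal H$ and $\|\dbar\tilde f\|_x\le Cr(x)^q$.

By Lemma \ref{extend}, $P\tilde f$ is holomorphic and equivariant, and $\sigma=\tilde f-P\tilde f$ satisfies
\begin{equation}\label{sigma}
\|\sigma\|_x\le Cr(x)^q\qquad\text{for every }x\in X.
\end{equation}

\emph{Step 3: the pointwise estimate.} Each $x\in X$ is the center of a holomorphic chart whose radius is a gauge and in which $\omega$, $\omega^{-1}$, $p$ and $\varphi$ have derivatives $O(1)$ up to order $m+2$. To obtain such charts over a $G$-compact set, cover a compact set by finitely many charts and move them by $G$.

Let $B$ be the ball of radius $r(x)^2$ in this chart. For small $s$ we have on $B$
\[d_x\le1,\qquad r\geq r(x)/2,\qquad|z|\le r(x)/4,\]
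and so $-\rho\geq r(x)^2/8$. Thus $B\subset M$. In Euclidean norms, \eqref{sigma} and \eqref{flat} give
\[\|\sigma\|_{L^2(B)}=O(1)r(x)^{q-1},\qquad\|\dbar\sigma\|_{C^m(B)}=O(1)r(x)^{q-m}.\]
The interior estimate for $\dbar$, scaled to a ball of radius $\varrho\le1$ in $\CC^n$, reads
\[\sum_{j\le m}|D^j\sigma(x)|\le C\varrho^{-m}\big(\varrho^{-n}\|\sigma\|_{L^2(B)}+\|\dbar\sigma\|_{C^m(B)}\big).\]
It holds for maps into $\EE_\CC$, as one sees by pairing with unit vectors. With $\varrho=r(x)^2$, the right side is
\[O(1)\big(r(x)^{q-1-2m-2n}+r(x)^{q-3m}\big)=O(1)r(x).\]
So for small $s$ the real part of $(P\tilde f)|_X$ is $\epsilon$-close to $f$ in $C^m$. This map is equivariant and analytic.
\end{proof}

\section{Embeddings in the regular representation}

\subsection{Induced maps and retractions}
We write $\langle du,du\rangle$ for the tensor induced by a map $u$ into a Hilbert space. The map $u$ is \emph{free} if its first and second partial derivatives are linearly independent at each point.

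For a smooth map $a:X\to\RR^N$ with support in $\supp c$, define
\[Ia:X\to L^2(G,\RR^N),\qquad(Ia)(x)(t)=a(tx).\]
Locally in $x$ the supports in $t$ lie in a fixed compact set. So $Ia$ is smooth. It is equivariant, and
\begin{equation}\label{induced}
\langle d(Ia),d(Ia)\rangle=\int_Gt^*\langle da,da\rangle\,dt .
\end{equation}

\begin{lemma}\label{smooth}
Let $\iota:X\to\RR^N$ be a smooth embedding and $b$ a smooth gauge. Then $u=b\,I(c,c\iota)$ is an equivariant embedding in $L^2(G,\RR^{N+1})$ with $|u|\geq b$. If $\iota$ is free, so is $u$.
\end{lemma}
\begin{proof}
Note that $u=I(bc,bc\iota)$. The bound on $|u|$ follows from the normalization of $c$.

Suppose that $u(x_k)\to u(x)$. Along a subsequence the convergence holds for almost every $t$, and so for some $t$ with $c(tx)>0$. Dividing by the first component gives $\iota(tx_k)\to\iota(tx)$, so $x_k\to x$ along this subsequence. Hence $u$ is injective and is a homeomorphism onto its image.

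If $c(tx)>0$, the components of $(bc,bc\iota)\circ t$ span the $1$-jets of functions at $x$. They span the $2$-jets if $\iota$ is free. So no nonzero differential operator of the corresponding order annihilates $u$ at $x$.
\end{proof}

We say that a $C^1$ map $h:X\to X$ is \emph{near the identity} if, for all $x$, the differential $dh_x$ is invertible and
\[\dist_g(x,h(x))<\min(1,\operatorname{inj}_g(x)).\]
This is an invariant open condition on $1$-jets. Such a map is a diffeomorphism. Indeed, it is a proper local diffeomorphism, hence a covering of each component. It is homotopic to the identity along geodesics, so the covering has one sheet.

\begin{lemma}\label{retract}
Let $u:X\to\EE$ be a smooth equivariant embedding. There are an invariant open set $U\supset u(X)$ and a smooth equivariant map $R:U\to X$ with $R\circ u=\mathrm{id}$. If $u$ is analytic, so is $R$. Moreover, there is a gauge $\epsilon$ such that every smooth map which is $\epsilon$-close to $u$ in $C^1$ is an embedding.
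\end{lemma}
\begin{proof}
Since $u$ is an embedding, a small ball about $u(x)$ has relatively compact preimage. So a point $\xi$ close to $u(x)$ has nearest points $u(y)$ in $u(X)$, and these $y$ are close to $x$. They solve $\langle\xi-u(y),\partial_ju(y)\rangle=0$. By the implicit function theorem the solution near $x$ is unique, and it depends smoothly, or analytically, on $\xi$.

Let $U$ be the set of points near which the nearest point is unique and has this regularity, and let $R(\xi)=y$. Both are canonical, so $U$ is invariant and $R$ is equivariant. By Section \ref{gauges} there is a gauge $\epsilon$ such that each $u'$ which is $\epsilon$-close to $u$ in $C^1$ maps into $U$, with $R\circ u'$ near the identity. Then $R\circ u'$ is a diffeomorphism, so $u'$ is an embedding.
\end{proof}

\subsection{Analytic embeddings and uniqueness}

\begin{proof}[Proof of Theorem \ref{embed}\,(1)]
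Apply Lemma \ref{smooth} with a Whitney embedding $\iota:X\to\RR^{2n+1}$ and $b=1+\tau$. By Theorem \ref{hilbert} and Lemma \ref{retract} we obtain an equivariant analytic embedding $u$ with $|u|\geq\tau$.

To see that $u$ is closed, suppose that $u(x_k)$ converges. Then $\tau(x_k)$ is bounded, so $x_k\in t_kK$ for a compact set $K$ and some $t_k\in G$. Choose $\delta>0$ and a compact set $K'$ containing the preimage of the $\delta$-neighborhood of $u(K)$. Fix $l$ with $|u(x_k)-u(x_l)|<\delta$ for all $k\geq l$. Then $t_l^{-1}x_k\in K'$ for $k\geq l$, so $(x_k)$ has a convergent subsequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{approx}]
The diagonal action on $X\times Y$ is proper. Let $u:X\times Y\to\EE$ be an equivariant analytic embedding, and let $R_Y:U\to Y$ be the second component of its retraction. The $m$-jets of maps $X\to U$ whose composition with $R_Y$ lies in $\mathcal U$ form an invariant open set. It contains the jets of $u\circ(\mathrm{id},f)$. By Theorem \ref{hilbert} it contains the jets of an equivariant analytic map $F$. Take $f'=R_Y\circ F$.
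\end{proof}

\begin{proof}[Proof of Corollary \ref{unique}]
Let $f:X\to Y$ be an equivariant $C^1$ diffeomorphism. Theorem \ref{approx} gives an equivariant analytic $f'$ such that $f^{-1}\circ f'$ is near the identity. Then $f'$ is a diffeomorphism, and its inverse is analytic by the inverse function theorem.
\end{proof}

\subsection{Isometric embeddings}
In this subsection \emph{regular} means smooth throughout or analytic throughout. The identities in the next proof are G\"unther's \cite{Gu}. The rescaled metric and the weight allow us to use them when $X/G$ is not compact.

\begin{prop}\label{perturb}
Let $u:X\to\EE$ be regular, equivariant and free, and let $\epsilon$ be a gauge. There is a gauge $\epsilon'$ with the following property. If $\eta$ is a regular invariant symmetric $2$-tensor which is $\epsilon'$-close to $0$ in $C^3$, then
\[\langle d(u+v),d(u+v)\rangle=\langle du,du\rangle+\eta\]
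for some regular equivariant $v:X\to\EE$ which is $\epsilon$-close to $0$ in $C^1$.
\end{prop}
\begin{proof}
Closeness up to an arbitrary gauge does not depend on the choice of $g$. So we may take $g$ and the small function $s$ to be regular. In the analytic case this is possible by Theorems \ref{embed}\,(1) and \ref{hilbert}, since a closed embedding induces a complete metric. In this proof $\nabla$ and $\Delta=\operatorname{tr}\nabla^2$ refer to $\hat g$, and $L=1-\Delta$.

\emph{Step 1: the linear operator.} Let $\mathcal C^j$ be the Banach space of invariant tensor fields of a given type for which
\[\|A\|_j=\sup\ s(x)^{-7}\|A\|_{C^{j,1/2}(|y|<1)}\]
is finite. The supremum is over all $x$ and all rescaled charts at $x$. We claim that $L:\mathcal C^2\to\mathcal C^0$ has an inverse whose norm is bounded independently of $s$.

A bounded solution of $LA=0$ satisfies $\Delta|A|^2\geq2|A|^2$. Since $\hat g$ is complete with bounded curvature, the Omori--Yau maximum principle \cite{Y} gives $A=0$.

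Given $H\in\mathcal C^0$, solve $LA=H$ with zero boundary values on an exhaustion of each component by smooth relatively compact domains. Kato's inequality gives $L|A|\le|H|$ where $A\neq0$, and Lemma \ref{scale} gives $L(s^7)\geq s^7/2$. By the maximum principle, $|A|\le C\|H\|_0s^7$. The interior Schauder estimates in the rescaled charts then give a global solution with $\|A\|_2\le C\|H\|_0$. It is invariant by uniqueness. This proves the claim.

\emph{Step 2: the system.} For a $1$-form $A$ and a symmetric $2$-tensor $B$, let $v=E(A,B)$ be defined at each point as the unique vector in the span of the first and second derivatives of $u$ with
\[\langle\nabla_iu,v\rangle=A_i,\qquad\langle\nabla_i\nabla_ju,v\rangle=B_{ij}.\]
The bundle map $E$ is regular and equivariant. In normal coordinates for $g$, the basis dual to the first and second derivatives of $u$ is $O(1)$, together with its derivatives up to order three. So in a rescaled chart at $x$ the $C^3$ norm of $E$ is $O(1)s(x)^{-2}$, and
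\begin{equation}\label{vsize}
\|v\|_{C^{2,1/2}(|y|<1)}\le O(1)s(x)^5\|(A,B)\|_2 .
\end{equation}

Put $(SA)_{ij}=\nabla_iA_j+\nabla_jA_i$ and $Q_{ij}=\langle\nabla_iv,\nabla_jv\rangle$. Since $\langle\nabla_iu,\nabla_jv\rangle=\nabla_jA_i-B_{ij}$, the equation to be solved is
\[\Xi:=SA-2B+Q-\eta=0 .\]
For smooth $v$, the Ricci identity gives $LQ=\beta-S\alpha$, where
\begin{align*}
\alpha_j&=\langle\Delta v,\nabla_jv\rangle,\\
\beta_{ij}&=Q_{ij}+2\langle\Delta v,\nabla_i\nabla_jv\rangle-2\langle\nabla^k\nabla_iv,\nabla_k\nabla_jv\rangle
-\operatorname{Ric}_i^kQ_{kj}-\operatorname{Ric}_j^kQ_{ik}.
\end{align*}
The commutator $T=LS-SL$ is a first order operator. Its coefficients are linear in the curvature of $\hat g$ and its first derivative, so $T:\mathcal C^2\to\mathcal C^0$ is bounded independently of $s$. A smooth solution of
\begin{equation}\label{system}
LA=\alpha,\qquad2LB=TA+\beta-L\eta
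\end{equation}
satisfies $L\Xi=SLA+TA-2LB+\beta-S\alpha-L\eta=0$.

\emph{Step 3: solution and regularity.} Consider the map $(A,B)\mapsto(A',B')$ given by
\[A'=L^{-1}\alpha,\qquad B'=\tfrac12L^{-1}(TA'+\beta)-\tfrac12\eta .\]
The tensors $\alpha$ and $\beta$ are quadratic in $(\nabla v,\nabla^2v)$. By \eqref{vsize}, on the unit ball of $\mathcal C^2$ their $\mathcal C^0$ norms and their Lipschitz constants are at most $\sup_XO(1)s^3$, which is as small as we please. So for small $s$ and $\|\eta\|_2\le1$, the map is a contraction of the unit ball. Its fixed point solves \eqref{system}. By \eqref{vsize}, $|v|+|dv|_g=O(1)s^4<\epsilon$.

The equations \eqref{system} form a determined second order system for the finitely many components of $A$ and $B$. They are polynomial in the $2$-jet of $(A,B)$, with regular coefficients. The principal part of the linearization at our solution differs from $(-\Delta,-2\Delta)$ by $O(1)s^3$, so the system is elliptic there. A $C^{2,1/2}$ solution of a nonlinear elliptic system is smooth if the system is smooth, and analytic if the system is analytic \cite{M2}. Hence $A$, $B$ and $v$ are regular.

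Now $\Xi$ is bounded and $L\Xi=0$, so $\Xi=0$ by Step 1. Finally, with $s$ fixed, choose $\epsilon'$ so that $\epsilon'$-closeness to $0$ in $C^3$ implies $\|\eta\|_2\le1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{embed}\,(2) and of its smooth version]
Let $h$ be the given metric. Adjoining all quadratic monomials to a Whitney embedding gives a free embedding $\iota:X\to\RR^{N_1}$, where $N_1$ depends only on $n$. Apply Lemma \ref{smooth} with $b$ small in $C^1$. We get a free equivariant embedding $u$ for which
\[h_1=h-\langle du,du\rangle\]
is positive definite. In the analytic case, replace $u$ by an analytic approximation in $C^2$ with the same properties. Let $\epsilon$ be the gauge given by Lemma \ref{retract} for $u$, and let $\epsilon'$ be the gauge given by Proposition \ref{perturb}.

By Nash's theorem \cite{N2} there are smooth functions $\phi_1,\dots,\phi_{N_0}$, not invariant, with $\sum d\phi_j^2=h_1$. Here $N_0$ depends only on $n$. For constants $\lambda_k>0$ put
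\[a_k=\lambda_k^{-1}c\,\theta_k\,\big(e^{i\lambda_k\phi_1},\dots,e^{i\lambda_k\phi_{N_0}}\big):X\to\CC^{N_0}.\]
Then
\[\langle da_k,da_k\rangle=c^2\theta_k^2h_1+N_0\lambda_k^{-2}\big(d(c\theta_k)\big)^2.\]
The $a_k$ with $k$ of a given parity have disjoint supports. Let $a=(\sum_{k\text{ even}}a_k,\sum_{k\text{ odd}}a_k)$ and $w=Ia$. Since $h_1$ is invariant, \eqref{induced} gives
\[\langle dw,dw\rangle=h_1+N_0\sum_k\lambda_k^{-2}\int_Gt^*\big(d(c\theta_k)\big)^2dt .\]
The integrals are smooth invariant tensors, and their supports are $G$-compact and locally finite. So if the $\lambda_k$ are large enough, then $\eta=h_1-\langle dw,dw\rangle$ is $\epsilon'/2$-close to $0$ in $C^3$.

In the analytic case, use Theorem \ref{hilbert} to replace $w$ by an analytic map, so close in $C^4$ that $\eta$ remains $\epsilon'$-close to $0$ in $C^3$. In either case $\eta$ is now regular. Let $v$ be given by Proposition \ref{perturb}. Then $u+v$ is an embedding, and $(u+v,w)$ is a regular equivariant embedding which induces
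\[\langle du,du\rangle+\eta+\langle dw,dw\rangle=h.\]
Its target is $L^2(G,\RR^N)$ with $N=N_1+1+4N_0$.
\end{proof}

\section{The group $\mathbb T^2\rtimes\mathbb Z$}\label{example}

We close with an action that is not covered by \cite{Ku,IK,K2} and for which an embedding can be written down. Let $\mathbb T^2=\RR^2/\mathbb Z^2$, and let
\[A=\begin{pmatrix}2&1\\1&1\end{pmatrix},\]
with eigenvalues $\lambda>1$ and $\lambda^{-1}$. The group $G=\mathbb T^2\rtimes_A\mathbb Z$ acts properly on $X=\mathbb T^2\times\RR$. The torus acts by translations, and the generator of $\mathbb Z$ acts by $(y,\xi)\mapsto(Ay,\xi+1)$.

Every continuous homomorphism from $G$ to a Lie group $H$ with finitely many components is trivial on $\mathbb T^2$. Indeed, the finitely many weights of $\mathbb T^2$ on the complexified Lie algebra of $H$ are permuted by $A$, so they all vanish. The image of $\mathbb T^2$ therefore centralizes the identity component of $H$. This component contains the image of some power $k\geq1$ of the generator, so $(A^k-1)\mathbb T^2=\mathbb T^2$ lies in the kernel. In particular, $X$ has no equivariant embedding in a finite-dimensional linear or affine representation.

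Write $e(y)=(e^{2\pi iy_1},e^{2\pi iy_2})$. For a positive function $\chi$ of sufficiently rapid decay, consider
\[u(y,\xi)=\Big(\chi(\xi-k)\,\big(1,e(A^{-k}y)\big)\Big)_{k\in\mathbb Z}\in\ell^2(\mathbb Z,\RR\oplus\CC^2).\]
This map is equivariant, with $\mathbb Z$ acting by shifts and $\mathbb T^2$ by rotations.

It is not enough for $\chi$ to be analytic. If $u$ is analytic, it has a bounded holomorphic extension near $(0,0)$. Evaluating this extension at small imaginary multiples of the eigenvectors of $A$ gives
\[\chi(k)\le C\exp(-\delta\lambda^{|k|})\]
for some $\delta>0$. Thus a Gaussian $\chi$ gives a smooth map which is not analytic.

On the other hand, take $\chi(\xi)=\exp(-\cosh b\xi)$ with $e^b>\lambda$. For $|\operatorname{Im}\xi|<\pi/(3b)$ we have
\[|\chi(\xi-k)|\le\exp\big(-\tfrac12\cosh b(\operatorname{Re}\xi-k)\big).\]
So the series defining $u$ converges locally uniformly in a complex neighborhood of $X$, and $u$ is analytic. The ratio $\chi(\xi)/\chi(\xi-1)$ is a diffeomorphism of $\RR$ onto $(0,\infty)$, and the component $k=0$ then determines $y$. Hence $u$ is an embedding. In general, such a doubly exponential cutoff is not available in closed form, and the Bergman projection of Section \ref{bergman} takes its place.

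We have not tried to make $N$ small in Theorem \ref{embed}. Is the least possible $N$, over all Lie groups, larger than it is for the trivial group?

\end{document}
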